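# First Homology Actions of Minimal Diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an identity block, which integer matrices are induced on the first homology group by minimal $C^\infty$ diffeomorphisms of closed manifolds. They are exactly the invertible matrices for which every irreducible factor of the characteristic polynomial has a root of modulus one, and the diffeomorphisms can be chosen volume-preserving. In particular, a smooth minimal diffeomorphism can have exponential growth in homology. For every finite $r$ the same classification holds for minimal $C^r$ diffeomorphisms of tori.

## 1. Introduction

### 1.1. Minimal diffeomorphisms

A homeomorphism is *minimal* if each of its orbits is dense. The classical sources of smooth minimal maps of closed manifolds are the following.

- Furstenberg's skew products on tori [Fur] act unipotently on homology.
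- The approximation by conjugation method of Anosov and Katok [AK], in the form given to it by Fathi and Herman [FH], produces maps isotopic to the identity.
- Herman's analytic example [Her] has positive entropy. It is a skew product over a rotation with fibre maps in a connected group, so all its eigenvalues on homology equal $1$.

Thus smooth minimal maps can be chaotic, but in none of these examples is the chaos forced by topology. We ask whether a minimal diffeomorphism can have an eigenvalue of modulus greater than one on homology. We know of no earlier example, even of class $C^1$.

### 1.2. Minimality and the first homology group

Call a matrix $A\in GL(d,\mathbb Z)$ *admissible* if every irreducible factor over $\mathbb Q$ of its characteristic polynomial has a root of modulus one. An argument going back to Franks [Fra] shows that minimal maps induce admissible matrices on $H_1$; see Lemma 2.1.

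Dos Santos and Urzúa-Luz [SU] proved that a minimal homeomorphism of $\mathbb T^n$, $n\le4$, has only roots of unity as eigenvalues on $H_1$. They left open whether this remains true for $n\ge5$. The first undecided matrices contain a Salem block, such as the companion matrix of
$$x^4-x^3-x^2-x+1. \tag{1}$$
This polynomial is irreducible and has two roots on the unit circle and two off it.

Differentiability is a serious constraint here. Zhang [Zha] proved that a diffeomorphism with a dominated splitting is never minimal. Hence no $C^1$-small perturbation of a toral automorphism with a Salem block can be minimal.

### 1.3. Free cycles and monodromy

Our construction has some resemblance to the method by which Dirbák [Dir] builds minimal group extensions. There a *free cycle*, that is, a cycle of the phase space which the acting group does not account for, yields arbitrarily small cocycles with a large effect, and this effect is computed by monodromy. Dense one-parameter subgroups then carry real cocycles into compact abelian groups.

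For an admissible $A$, the central directions contain a dense one-parameter subgroup of $\mathbb T^d$, and a point can be moved along them by small perturbations. The difficulty is that the move must begin long before the target is reached. Its size therefore depends on the distant future of the point, which a smooth perturbation cannot see.

We obtain this information from an analogue of a free cycle. Carrying an orbit slowly around the cycle is a small perturbation, but the monodromy copies the point into an auxiliary torus. There the copy is iterated faster than the original, and so it predicts the future. Afterwards the whole operation is undone.

### 1.4. The main aims

**(1)** *Describe the actions on $H_1$ of minimal $C^\infty$ diffeomorphisms.*

Theorem 5.2 shows that every admissible $A$, extended by an identity block, is induced by a volume-preserving minimal $C^\infty$ diffeomorphism of a closed aspherical manifold. By Lemma 2.1, no other matrix is.

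**(2)** *Realize these actions differentiably on tori.*

Theorem 5.3 shows that for admissible $A$, finite $r$ and $k\ge 2d+3$, the matrix $A\oplus I_k$ is induced by a minimal $C^r$ diffeomorphism of $\mathbb T^{d+k}$. The polynomial (1) gives examples on $\mathbb T^n$ for all $n\ge12$. In these dimensions the question from [SU] thus has a negative answer even for $C^r$ diffeomorphisms. We do not obtain $C^\infty$ examples on tori.

Section 2 contains three elementary lemmas. Section 3 introduces two model systems and the notion of an attainable set. Section 4 carries out the prediction, and Section 5 completes the proofs.

## 2. Preliminaries

### 2.1. Conventions

Manifolds are connected, and *smooth* means $C^\infty$. A volume is a smooth positive density. We write $\mathbb T=\mathbb R/\mathbb Z$ and $\operatorname{ex}(t)=\exp(2\pi\sqrt{-1}\,t)$.

### 2.2. The hyperbolic obstruction

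The following fact is known; compare [Fra] and [SU].

**Lemma 2.1.** *A minimal homeomorphism $F$ of a closed manifold $M$ induces an admissible matrix on $H_1(M;\mathbb Z)$ modulo torsion.*

*Proof.* Otherwise $H^1(M;\mathbb Z)=[M,\mathbb T]$ has a non-zero invariant subgroup on which no eigenvalue has modulus one. A basis of this subgroup gives a map $\pi\colon M\to\mathbb T^j$ that is not null-homotopic, a hyperbolic matrix $A'\in GL(j,\mathbb Z)$ and a continuous map $c\colon M\to\mathbb R^j$ with $\pi F=A'\pi+c$.

Geometric series in the stable and unstable subspaces of $A'$ give a continuous solution $f\colon M\to\mathbb R^j$ of $A'f-fF=c$. Then $h=\pi+f$ satisfies $hF=A'h$, so $h(M)$ is a connected minimal set of $A'$. Minimal sets of hyperbolic toral automorphisms are zero-dimensional [Bow]. Hence $h$ is constant and $\pi$ is null-homotopic, a contradiction. ∎

### 2.3. Dense central directions

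Let $L\in GL(D,\mathbb Z)$ be admissible, and let its characteristic polynomial have $l$ distinct irreducible factors. Choose a root $\zeta_j=\operatorname{ex}(\omega_j)$, $\omega_j\in\mathbb R$, of the $j$-th factor, and put $\omega=(\omega_1,\dots,\omega_l)$. On the generalized eigenspace $E_j\subseteq\mathbb C^D$ of $\zeta_j$, write $L=\zeta_j(I+N_j)$. Fix $s$ with $N_j^{s+1}=0$ for all $j$.

Call $\beta$ *independent* if it is not in the rational span of $1,\omega_1,\dots,\omega_l$. For such $\beta$, Kronecker's theorem shows that the closure of $\{k(\beta,\omega):k\ge0\}$ in $\mathbb T\times\mathbb T^l$ contains $\mathbb T\times\{0\}$.

**Lemma 2.2.** *There are $\xi_j\in E_j$ such that the ray spanned by $\mathbf e=\operatorname{Re}\sum_j\xi_j$ is dense in $\mathbb T^D$.*

*Proof.* Let $Q$ be the space of rational linear forms that vanish on $\operatorname{Re}\sum_jE_j$, or equivalently on every $E_j$. It is invariant under the transpose of $L$. If $Q\ne0$, then some $\zeta_j$ is an eigenvalue on $Q\otimes\mathbb C$. A corresponding eigenvector vanishes on $E_j$ and on all other generalized eigenspaces, which is absurd.

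So $Q=0$. Since $\operatorname{Re}\sum_jE_j$ is not a countable union of proper subspaces, it contains a vector annihilated by no non-zero rational form. Kronecker's theorem applies to this vector. ∎

### 2.4. Hitting a ball along a dense ray

The time needed to reach a ball along a ray cannot be chosen continuously. It can if several attempts are allowed. The general position argument below is of the kind used for small boundaries in [Lin].

**Lemma 2.3.** *Let $\mathbf e$ span a dense ray in $\mathbb T^D$ and let $V\subseteq\mathbb T^D$ be an open ball. There is $R>0$ with the following property. Given $m>d$ and smooth maps $L_1,\dots,L_m\colon\mathbb T^d\to\mathbb T^D$, there are smooth functions $\tau_i\colon\mathbb T^d\to[0,R]$ such that every $y\in\mathbb T^d$ satisfies $L_i(y)+\tau_i(y)\mathbf e\in V$ for some $i$.*

*Proof.* By compactness, the sets $V-t\mathbf e$, $0\le t\le R$, cover $\mathbb T^D$ for some $R$. Divide $\mathbb T^D$ into cubes so small that every translate of a cube lies in one of these sets. Let $W$ be the union of their faces.

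The map
$$\mathbb T^d\times W^m\ni(y,w_1,\dots,w_m)\mapsto(L_i(y)-w_i)_{i=1}^m\in(\mathbb T^D)^m$$
has image of measure zero, because $d+m(D-1)<mD$. Choose $(a_1,\dots,a_m)$ outside the image. Then the open sets $P_i=\{y:L_i(y)\notin W+a_i\}$ cover $\mathbb T^d$.

On $P_i$ there is a locally constant function $t_i$ with values in $[0,R]$ such that $L_i(y)+t_i(y)\mathbf e\in V$. Take smooth functions $\chi_i\colon\mathbb T^d\to[0,1]$ supported in $P_i$ such that the sets $\{\chi_i=1\}$ cover $\mathbb T^d$, and put $\tau_i=\chi_it_i$. ∎

## 3. Fundamental tools

### 3.1. Two models

Fix an admissible $A\in GL(d,\mathbb Z)$ and an integer $m>d$. Put $Z=\mathbb T^m$ and $z^*=(\frac12,\dots,\frac12)$. Each model consists of:

- a closed manifold $Y$ with a diffeomorphism $B$;
- a flow $\psi$ on $Y$ commuting with $B$;
- a smooth *speed function* $a\colon\mathbb T\to\mathbb R$;
- an admissible matrix $L\in GL(D,\mathbb Z)$ and an embedding $\iota\colon\mathbb T^d\to\mathbb T^D$.

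**The toral model.** Fix an integer $r\ge1$. Let $Y=\mathbb T^d\times Z$, $B=A\times\mathrm{id}$, $D=d$, $L=A$ and $\iota(y)=y$.

Identify each circle factor of $Z$ with $\mathbb R\cup\{\infty\}$ by $z\mapsto-\cot\pi z$. Then $(0,1)^m$ becomes $\mathbb R^m$ and $z^*$ becomes $0$. In these coordinates let $\psi^t$ be multiplication by $e^t$, and let $\Phi^c$ be translation by $c\in\mathbb R^m$. Both actions are smooth on $Z$, and $\psi^t\Phi^c\psi^{-t}=\Phi^{e^tc}$.

Put $\lambda=\max(\|A\|,\|A^{-1}\|)$ and fix $\Lambda>2r\log\lambda$. Choose $a$ with $|a|\le\Lambda$, equal to $0$ near $0$ and to $\pm\Lambda$ near $\pm\frac14$. For uniform notation, let $O=\{o\}$ be a point.

**The bundle model.** Let $D=2d$, $L=A\oplus I_d$ and $\iota(y)=(y,y)$. Let $\Sigma$ be a closed orientable surface of genus two with an area form and a base point $o$. The group $\pi_1(\Sigma,o)$ maps onto the free group on two of its standard generators, one from each handle. Represent these generators by smooth simple closed curves $c_1,c_2$ through $o$.

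There is therefore a flat bundle $Y\to\Sigma$ with fibre $\mathbb T^d\times\mathbb T^d\times Z$ whose monodromies along $c_1$ and $c_2$ are
$$(y,w,z)\mapsto(y,Aw,z)\qquad\text{and}\qquad(y,w,z)\mapsto(y,w+y,z), \tag{2}$$
and whose monodromies along the other two generators are trivial. The area form and Haar measure define a volume on $Y$.

The map $(y,w,z)\mapsto(Ay,Aw,z)$ commutes with both monodromies. So it defines a diffeomorphism $B_1$ of $Y$ covering the identity. A *lifted flow* is the horizontal lift of an area-preserving flow on $\Sigma$. Lifted flows preserve volume and commute with $B_1$.

Rotate an annulus around $c_1$, with the speed cut off near its boundary, and do the same for $c_2$. This gives lifted flows $\psi$ and $\Phi$ whose time-one maps act over a small open disc $O\ni o$ by the first and the second map in (2), respectively. Put $B=\psi^{-1}B_1$, where $\psi^{-1}$ is the map at time $-1$. The curve $c_2$ plays the role of the free cycle.

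Choose $a$ even, with $a(v+\frac12)=2-a(v)$, equal to $0$ near $0$ and to $1$ near $\frac14$.

**Common notation.** In both models $Y$ contains an open set $\mathbb T^D\times Z\times O$ on which
$$B(u,z,p)=(Lu,z,p).$$
In the bundle model $u=(y,w)$. Write $Y_o=\mathbb T^D\times Z\times\{o\}$.

Let $l$ and $\omega$ be associated with $L$ as in Section 2.3. On $M=\mathbb T\times\mathbb T^l\times\mathbb T\times Y$ define
$$S_\alpha(\theta,\varphi,v,x)=\big(\theta+\alpha,\ \varphi+\omega,\ v,\ \psi^{a(v)}Bx\big),\qquad\alpha\in\mathbb R.$$

Fix $\varepsilon_0>0$ such that $a$ is constant on the $\varepsilon_0$-neighbourhood of each of $0,\frac14,-\frac14$. Fix a smooth function $\kappa$ on $\mathbb T$ supported in $(-\varepsilon_0,\varepsilon_0)$ with $\kappa(0)=1$. Let $\mu$ be the product of $\kappa(v)$ and a smooth function of $p$ that has compact support in $O$ and equals $1$ at $o$. On the support of $\mu$, the map $S_\alpha$ fixes $v,z,p$ and sends $u$ to $Lu$.

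In the toral model, $\mathcal D$ denotes the group of $C^r$ diffeomorphisms of $M$. In the bundle model, it denotes the group of volume-preserving $C^\infty$ diffeomorphisms. With its usual topology, $\mathcal D$ is a completely metrizable topological group. Every conjugacy constructed below belongs to $\mathcal D$.

### 3.2. Attainable sets

We use a Baire category scheme in the manner of [FH], arranged so that density can be proved in stages.

Let $\mathcal A$ be the closure of $\{HS_\alpha H^{-1}:H\in\mathcal D,\ \alpha\in\mathbb R\}$ in $\mathcal D$. For an open set $U\subseteq M$, let $\mathcal A(U)$ consist of those $F\in\mathcal A$ all of whose orbits meet $U$. By compactness of $M$, it is open in $\mathcal A$.

**Definition 3.1.** An open set $U$ is *good* if every $S_\alpha$ lies in the closure of $\mathcal A(U)$. A compact set is *attainable* if all its open neighbourhoods are good.

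Clearly $M$ is attainable, and so is every compact set containing an attainable one.

**Lemma 3.2.** *Let $U\subseteq M$ be open. Suppose that for every rational $\alpha$ and every open neighbourhood $\mathcal U$ of $S_\alpha$ in $\mathcal D$ there are $H\in\mathcal D$, $\beta\in\mathbb R$ and an attainable set $C$ with*
$$HS_\beta H^{-1}\in\mathcal U\qquad\text{and}\qquad C\subseteq\bigcup_{k\in\mathbb Z}S_\beta^k(H^{-1}U).$$
*Then $U$ is good.*

**Remark 3.3.** Taking $\beta=\alpha$, we see that a map $H\in\mathcal D$ commuting with all $S_\alpha$ preserves attainability. Translations in $\theta$ and $\varphi$ are such maps.

*Proof of Lemma 3.2.* Choose an open set $V\supseteq C$ whose closure is covered by finitely many of the sets $S_\beta^k(H^{-1}U)$. This remains true when $S_\beta$ is replaced by any $G$ close enough to it.

Since $V$ is good, we may take such a $G$ in $\mathcal A(V)$ with $HGH^{-1}\in\mathcal U$. Every orbit of $G$ meets $V$, and hence meets $H^{-1}U$. Thus $HGH^{-1}\in\mathcal A(U)\cap\mathcal U$. This proves the claim for rational $\alpha$, and the general case follows because $S_\alpha$ is continuous in $\alpha$. ∎

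### 3.3. Changing the speed

The next lemma lets the speed follow a prescribed schedule during a small fraction of the time. For a smooth $\gamma\colon\mathbb T\to\mathbb R$, put
$$H_\gamma(\theta,\varphi,v,x)=(\theta,\varphi,v+\gamma(\theta),x).$$

**Lemma 3.4.** *Let $\alpha$ be rational with denominator $q$, and let $\mathcal U$ be an open neighbourhood of $S_\alpha$. There is $\eta\in(0,\frac1{8q})$ with the following property. For every smooth $\frac1q$-periodic function $\gamma$ supported in $[-\eta,\eta]+\frac1q\mathbb Z$, there is a smooth function $b(\theta,v)$, $\frac1q$-periodic in $\theta$, with*
$$b(\theta,v)=a(v+\gamma(\theta))\qquad\text{for }|\theta|\le2\eta,$$
*such that the maps*
$$T_\delta(\theta,\varphi,v,x)=\big(\theta+\alpha+\delta,\ \varphi+\omega,\ v,\ \psi^{b_\delta(\theta,v)}Bx\big),\qquad b_\delta(\theta,v)=\int_0^1b(\theta+t\delta,v)\,dt,$$
*satisfy:*

(a) *$T_\delta\to T_0$ as $\delta\to0$, and $H_\gamma T_0H_\gamma^{-1}\in\mathcal U$;*

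(b) *for $\delta>0$ we have $T_\delta=G_\delta S_{\alpha+\delta}G_\delta^{-1}$, where $G_\delta\in\mathcal D$ preserves $\theta,\varphi,v$ and fixes $\{\theta=0\}$ pointwise.*

*Proof.* Fix a smooth $\frac1q$-periodic function $\nu$ with integral $1$ over $\mathbb T$ that vanishes on $[-\frac1{4q},\frac1{4q}]$. Put
$$c(v)=\int_{\mathbb T}\big(a(v)-a(v+\gamma(\theta))\big)\,d\theta,\qquad b(\theta,v)=a(v+\gamma(\theta))+\nu(\theta)c(v).$$
For every $j$ we have $\|c\|_{C^j}\le4q\eta\|a\|_{C^j}$, whatever $\gamma$ is.

The functions $\gamma$ and $\nu$ have disjoint supports. So $H_\gamma T_0H_\gamma^{-1}$ is obtained from $S_\alpha$ by replacing $a(v)$ with $a(v)+\nu(\theta)c(v)$. It lies in $\mathcal U$ once $\eta$ is small. The convergence in (a) is clear.

The mean of $b(\cdot,v)$ is $a(v)$. Hence $\rho(\theta,v)=\int_0^\theta(b(t,v)-a(v))\,dt$ is $\frac1q$-periodic in $\theta$, and
$$\rho(\theta+\alpha+\delta,v)-\rho(\theta,v)=\delta\big(b_\delta(\theta,v)-a(v)\big).$$
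So (b) holds with $G_\delta$ acting on $x$ by $\psi^{\rho(\theta,v)/\delta}$. ∎

**Corollary 3.5.**

(a) *If $C\subseteq\{\theta=0\}$ is attainable, then so is every translate of $C$ in the variable $v$.*

(b) *Every level set $\{v=v_0\}$ is attainable.*

*Proof.* Apply Lemma 3.2 with $H=H_\gamma G_\delta$ and $\beta=\alpha+\delta$, where $\delta>0$ is small.

For (a), let $\gamma(0)$ be the required translation. Then $H(C)$ is the translate.

For (b), let $\gamma$ take all values in $[0,1]$ and let $\beta$ be irrational. If $U$ contains the points with $v$ close to $v_0$, then $H^{-1}U$ contains the points with $v+\gamma(\theta)$ close to $v_0$. Every orbit of $S_\beta$ meets this set, so we may take $C=M$. ∎

### 3.4. Localization

Write $X=\mathbb T\times Y$ and $S'(v,x)=(v,\psi^{a(v)}Bx)$. Let $\mathcal Z$ be the group generated by the smooth flows on $X$ that commute with $S'$ and, in the bundle model, preserve volume. The following lemma adapts the argument of Glasner and Weiss [GW].

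**Lemma 3.6.** *Let $C,C^*\subseteq X$ be compact. Suppose that $C$ has arbitrarily small $S'$-invariant open neighbourhoods, and that each point of $C^*$ is mapped into $C$ by an element of $\mathcal Z$. If $\mathbb T\times\mathbb T^l\times C^*$ is attainable, then so is $\{(0,0)\}\times C$.*

*Proof.* Let $\alpha$ have denominator $q$. A given neighbourhood $U$ of $\{(0,0)\}\times C$ contains an open product $I\times I'\times V$, where $V\supseteq C$ is $S'$-invariant and $I$ is an interval shorter than $1/q$.

Choose finitely many $h_j\in\mathcal Z$ and $\varphi^{(i)}\in\mathbb R^l$ such that the sets $h_j^{-1}V$ cover $C^*$ and the sets $I'-\varphi^{(i)}$ cover $\mathbb T^l$. Take open intervals $I_{ij}\subseteq I$ with disjoint closures.

Multiplying flow times by bump functions of $\theta$, we obtain smooth $\frac1q$-periodic families $h_\theta\in\mathcal Z$ and $g(\theta)\in\mathbb R^l$ that equal $h_j$ and $\varphi^{(i)}$ on $I_{ij}$. The map
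$$H(\theta,\varphi,\bar x)=(\theta,\varphi+g(\theta),h_\theta\bar x),\qquad \bar x\in X,$$
commutes with $S_\alpha$. So $HS_\beta H^{-1}\to S_\alpha$ as $\beta\to\alpha$.

Take $\beta$ independent. Given $(\theta,\varphi,\bar x)$ with $\bar x\in C^*$, choose $i,j$ with $\varphi+\varphi^{(i)}\in I'$ and $h_j\bar x\in V$. For some $k$ we have $\theta+k\beta\in I_{ij}$ and $\varphi+k\omega+\varphi^{(i)}\in I'$. Also $h_jS'^k\bar x=S'^kh_j\bar x\in V$. Hence $HS_\beta^k(\theta,\varphi,\bar x)\in U$, and Lemma 3.2 applies. ∎

Let $C_0\subseteq M$ be the $d$-torus defined by
$$\theta=0,\quad\varphi=0,\quad v=0,\quad p=o,\quad z=z^*,$$
together with $w=0$ in the bundle model.

**Proposition 3.7.** *The set $C_0$ is attainable.*

*Proof.* We proceed in two steps.

*1st step. The set $\mathbb T\times\mathbb T^l\times\{0\}\times Y_o$ is attainable.*

In the toral model this is Corollary 3.5(b). In the bundle model, $S'=\mathrm{id}\times B_1$ when $|v-\frac14|<\varepsilon_0$. So every lifted flow, with its time multiplied by $\kappa(v-\frac14)$, commutes with $S'$.

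Area-preserving flows generate a transitive group on $\Sigma$. Thus Lemma 3.6 applies to $C^*=\{\frac14\}\times Y$ and $C=\{\frac14\}\times Y_o$. It shows that $\{(0,0,\frac14)\}\times Y_o$ is attainable. Now use Corollary 3.5(a) and pass to a larger set.

*2nd step. The set $C_0$ is attainable.*

Consider the flows that translate $z\in\mathbb T^m$, and in the bundle model also $w$, with velocity $\mu$ times a constant vector. They commute with $S'$, and they move any point of $C^*=\{0\}\times Y_o$ into the projection $C$ of $C_0$ to $X$. Near $C$ the map $S'$ changes only $y$, so $C$ has small invariant neighbourhoods. Apply Lemma 3.6 again. ∎

## 4. Attainability of graphs

So far all conjugacies have been built without reference to the position $y$. We now make the auxiliary coordinates record an arbitrary function of it. For a smooth map $\sigma\colon\mathbb T^d\to(0,1)^m$, put
$$C_\sigma=\big\{(0,0,0,\iota(y),\sigma(y),o):y\in\mathbb T^d\big\}.$$

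Both proofs below use the same reduction. Let $\alpha$, $\mathcal U$ and $\eta$ be as in Lemma 3.4, and put $\ell=\eta/4$. We choose a smooth function $\gamma_*$ supported in $[-4,4]$ with $\gamma_*(0)=0$, and let $\gamma$ be the $\frac1q$-periodic extension of $\gamma_*(\theta/\ell)$. We then construct maps $K_\delta\in\mathcal D$ with
$$K_\delta T_\delta K_\delta^{-1}\to T_0\quad\text{as }\delta\to0^+,\qquad K_\delta(C_0)=C, \tag{3}$$
where $C\subseteq\{\theta=0\}$ is a prescribed set.

For small $\delta$, the map $H=H_\gamma K_\delta G_\delta$ then satisfies $HS_{\alpha+\delta}H^{-1}\in\mathcal U$ and $H(C_0)=C$. So $C$ is attainable, by Lemma 3.2 and Proposition 3.7.

### 4.1. Prediction by monodromy

**Proposition 4.1.** *In the bundle model, every $C_\sigma$ is attainable.*

**Remark 4.2.** The conjugacy below carries an orbit once around $c_2$, which adds $y$ to $w$. The coordinate $w$ then runs ahead of $y$, waits for it, and runs ahead again to regain the time spent waiting. Finally the orbit is carried back around $c_2$.

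*Proof of Proposition 4.1.* We proceed in three steps.

*1st step. We choose the schedule.*

Let $\gamma_0\colon[-1,1]\to\mathbb R$ be smooth, odd and equal to $\pm\frac14$ near $\pm1$. Let $\gamma_*$ be smooth, odd and supported in $[-4,4]$, with
$$\gamma_*(t)=\begin{cases}\gamma_0(t),&0\le t\le1,\\ \frac12+\gamma_0(2t-3),&1\le t\le2,\\ \frac34,&2\le t\le3.\end{cases}$$
For $|\theta|\le2\eta$ put
$$\varrho(\theta,v)=\int_{-2\ell}^\theta\big(b(t,v)-1\big)\,dt.$$

Translation by $\frac12$ changes the sign of $a-1$. Hence, for every $v$, the integral of $a(v+\gamma_*(t))-1$ over each of $[-2,-1]$ and $[1,2]$ equals $-\frac12$ times its integral over $[-1,1]$. The integral over $[-2,2]$ therefore vanishes.

The integrand is zero for $2\le|t|\le3$ and $|v|<\varepsilon_0$. For $v=0$ it is even in $t$. Consequently,
$$\varrho(0,0)=0,\qquad\varrho(\theta,v)=0\quad\text{if }2\ell\le|\theta|\le3\ell\text{ and }|v|<\varepsilon_0. \tag{4}$$

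*2nd step. We verify (3) for $C=\{(0,0,0,(y,y),z^*,o):y\in\mathbb T^d\}$.*

Let $\chi$ be smooth, supported in $(-3\ell,3\ell)$ and equal to $1$ near $[-2\ell,2\ell]$. For $|\theta|\le2\eta$, let $K_\delta$ preserve $\theta,\varphi,v$ and act on $x$ by
$$\psi^{\varrho(\theta,v)/\delta}\,\Phi^{\chi(\theta)\kappa(v)}\,\psi^{-\varrho(\theta,v)/\delta}.$$
Extend it $\frac1q$-periodically in $\theta$, and by the identity elsewhere. By (4), it acts as $\Phi^1$ at $\theta=v=0$. So $K_\delta(C_0)=C$, by (2).

Let $\delta$ be small and $|\theta|\le\eta$. Since $B=\psi^{-1}B_1$, the map $T_\delta$ acts on $x$ by
$$\psi^{(\varrho(\theta+\delta,v)-\varrho(\theta,v))/\delta}B_1.$$
As $B_1$ commutes with $\psi$ and $\Phi$, the map $K_\delta T_\delta K_\delta^{-1}$ acts on $x$ by
$$\psi^{\varrho(\theta+\delta,v)/\delta}\,\Phi^{(\chi(\theta+\delta)-\chi(\theta))\kappa(v)}\,\psi^{-\varrho(\theta,v)/\delta}B_1.$$

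If the exponent of $\Phi$ is non-zero, then $|v|<\varepsilon_0$, and both $|\theta|$ and $|\theta+\delta|$ lie in $[2\ell,3\ell]$. In that case both values of $\varrho$ vanish, by (4). So in all cases the action on $x$ is that of $T_\delta$ followed by
$$\Phi^{(\chi(\theta+\delta)-\chi(\theta))\kappa(v)}.$$
The same holds periodically in $\theta$, and for the remaining values of $\theta$ the two maps coincide. The exponent tends to $0$ in $C^\infty$. This proves (3), so $C$ is attainable.

*3rd step. We pass from $C$ to $C_\sigma$.*

The map that adds $\mu\cdot(\sigma(w)-z^*)$ to $z$ commutes with every $S_\alpha$ and sends $C$ to $C_\sigma$. Apply Remark 3.3. ∎

### 4.2. Prediction by amplification

**Proposition 4.3.** *In the toral model, every $C_\sigma$ is attainable.*

**Remark 4.4.** Here the future position is written directly into $z$ with a tiny amplitude, which $\psi$ then enlarges. This is the only place where $r$ must be finite.

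*Proof of Proposition 4.3.* We verify (3) for $C=C_\sigma$ in two steps.

*1st step. We construct $K_\delta$.*

Let $\gamma_*$ equal $\frac14$ on $[-2,-\frac14]$ and $-\frac14$ on $[\frac14,2]$. Then, for $|v|<\varepsilon_0$,
$$b=\Lambda\ \text{ on }[-2\ell,-\tfrac\ell4],\qquad b=-\Lambda\ \text{ on }[\tfrac\ell4,2\ell],\qquad|b|\le\Lambda\ \text{ in between}. \tag{5}$$

Let $\tilde\sigma\colon\mathbb T^d\to\mathbb R^m$ be $\sigma$ written in the coordinates $-\cot\pi z$. Let $\chi$ be smooth and supported in $(-\frac12,\frac12)$, with $\chi(0)=1$. Let $P$ act on $z$ by $\Phi^{\chi(\theta/\delta)\kappa(v)\tilde\sigma(y)}$ when $|\theta|\le\delta/2$, and trivially otherwise. Put $\beta=\alpha+\delta$ and $P_k=T_\delta^kPT_\delta^{-k}$.

Then $P_k$ acts on $z$ by $\Phi^{f_k(\theta,v,y)}$. For $|\theta|\le\delta/2$,
$$f_k(\theta+k\beta,v,y)=e^{t_k(\theta,v)}\chi(\theta/\delta)\kappa(v)\,\tilde\sigma(A^{-k}y),\qquad t_k(\theta,v)=\frac1\delta\int_\theta^{\theta+k\delta}b(t,v)\,dt,$$
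and $f_k=0$ elsewhere. In particular, the maps $P_k$ commute.

Let $n=\lfloor\ell/\delta\rfloor$ and $K_\delta=\prod_{|k|\le n}P_k$. For $0<|k|\le n$, the support of $P_k$ misses $\{\theta=0\}$, as one sees modulo $1/q$. Hence $K_\delta(C_0)=P(C_0)=C_\sigma$.

*2nd step. We prove the convergence.*

The product telescopes:
$$K_\delta T_\delta K_\delta^{-1}=P_{-n}P_{n+1}^{-1}T_\delta.$$
Let $k\in\{-n,n+1\}$, $|\theta|\le\delta/2$ and $|v|<\varepsilon_0$. By (5),
$$t_k\le\frac1\delta\Big(\frac{\Lambda\ell}4-\frac{3\Lambda\ell}4\Big)+O(1)=-\frac{\Lambda n}2+O(1).$$
The derivatives of $t_k$ up to order $r$ are $O(n)$, and $1/\delta=O(n)$. Therefore
$$\|f_k\|_{C^r}=O\big(n^r\lambda^{rn}e^{-\Lambda n/2}\big).$$
This tends to $0$ because $\Lambda>2r\log\lambda$. So $P_{-n}$ and $P_{n+1}$ tend to the identity in $C^r$, and (3) follows. ∎

## 5. First homology actions

### 5.1. Attainability of points

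We now use the recorded information to displace $u$ along the dense central ray. This is where admissibility enters.

**Proposition 5.1.** *In both models, every point of $M$ is attainable.*

*Proof.* In the first three steps, $U$ is an open neighbourhood of a point of $\{(0,0,0)\}\times Y_o$. We show that $U$ is good by checking the hypothesis of Lemma 3.2 at a rational $\alpha$ with denominator $q$.

*1st step. We make the choices that do not depend on $\delta$.*

The set $U$ contains a product
$$I\times I'\times\{0\}\times V'\times(J_1\times\dots\times J_m)\times\{o\}.$$
Here $I$ is an open interval shorter than $\frac1{2q}$, $I'$ is an open neighbourhood of $0$, $V'$ is an open ball, and the $J_i\subseteq(0,1)$ are non-degenerate closed intervals. Let $V$ be a smaller ball concentric with $V'$.

Take $\xi_j$ and $\mathbf e$ from Lemma 2.2, and take $R$ from Lemma 2.3. Put $\mathbf e(\varphi)=\operatorname{Re}\sum_j\operatorname{ex}(\varphi_j)\xi_j$. Shrink $I'$ so that
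$$V+t(\mathbf e(\varphi)-\mathbf e)\subseteq V'\qquad\text{for }0\le t\le R,\ \varphi\in I'. \tag{6}$$

Let $f_i\colon\mathbb T\to\mathbb R$ be smooth and map $J_i$ affinely onto $[0,R]$. Choose $\varepsilon>0$ and open intervals $I_1,\dots,I_m\subseteq I$ at mutual distances greater than $\varepsilon$. Let $\chi$ be smooth, supported in $(-\frac\varepsilon2,\frac\varepsilon2)$ and equal to $1$ near $0$.

*2nd step. We construct an almost equivariant displacement.*

Let $\delta>0$ be small, with $\beta=\alpha+\delta$ independent. Let $g$ be the $\frac1q$-periodic extension of $\chi(\theta)\binom{\theta/\delta}{s}$, and write $\Delta g(\theta)=g(\theta+\delta)-g(\theta)$. Define
$$E(\theta,\varphi)=\operatorname{Re}\sum_{j=1}^l\operatorname{ex}(\varphi_j)\sum_{h=0}^s\Delta^{s-h}g(\theta)\,N_j^h\xi_j.$$
This function vanishes unless $\theta\in(-\varepsilon,\varepsilon)+\frac1q\mathbb Z$. Since $\Delta^{s-h}g(0)=\binom0h$, we have $E(0,\varphi)=\mathbf e(\varphi)$.

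We have $L=\zeta_j(I+N_j)$ on $E_j$ and $N_j^{s+1}=0$. So the sum over $h$ telescopes, and
$$E(\theta+\beta,\varphi+\omega)-LE(\theta,\varphi)=\Delta^{s+1}g(\theta)\,\mathbf e(\varphi+\omega). \tag{7}$$
The functions $\delta^sg$ are bounded in $C^\infty$ as $\delta\to0$. Hence $\Delta^{s+1}g=O(\delta)$ in every $C^j$ norm.

Choose integers $k_i\ge0$ with $k_i\beta\in I_i$ and $k_i\omega\in I'$. Let $H$ be the map that adds
$$\mu\cdot\sum_{i=1}^mf_i(z_i)\,E(\theta-k_i\beta,\varphi)$$
to $u$ and preserves all other coordinates. By (7), the map $HS_\beta H^{-1}$ differs from $S_\beta$ by adding to $u$ a term that is $O(\delta)$ in every $C^j$ norm, uniformly in the $k_i$. So $HS_\beta H^{-1}$ is as close to $S_\alpha$ as we wish. Fix such a $\delta$.

*3rd step. We find a graph whose orbits meet $H^{-1}U$.*

Apply Lemma 2.3 to the maps $L_i=L^{k_i}\iota$, and put $\sigma_i=(f_i|_{J_i})^{-1}\circ\tau_i$. Then $\sigma=(\sigma_1,\dots,\sigma_m)$ is smooth and takes values in $J_1\times\dots\times J_m$.

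At $\theta=k_i\beta$, only the $i$-th summand in the definition of $H$ can be non-zero. Hence $HS_\beta^{k_i}$ sends the point of $C_\sigma$ with parameter $y$ to
$$\big(k_i\beta,\ k_i\omega,\ 0,\ L_i(y)+\tau_i(y)\mathbf e(k_i\omega),\ \sigma(y),\ o\big).$$
By Lemma 2.3 and (6), this point lies in $U$ for some $i$. The set $C_\sigma$ is attainable by Proposition 4.1 or 4.3. So Lemma 3.2 shows that $U$ is good.

*4th step. We pass to arbitrary points.*

All points of $\{(0,0,0)\}\times Y_o$ are now attainable. By Corollary 3.5(a), so are all points of $\{(0,0,\frac14)\}\times Y_o$.

In the toral model $Y_o=Y$. In the bundle model, the flows from the first step of the proof of Proposition 3.7 commute with all $S_\alpha$, and they carry these points to all points of $\{(0,0,\frac14)\}\times Y$. Translations in $v$, and then in $\theta$ and $\varphi$, finish the proof by Corollary 3.5(a) and Remark 3.3. ∎

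### 5.2. The classification

**Theorem 5.2.** *For $A\in GL(d,\mathbb Z)$ the following conditions are equivalent:*

1. *$A$ is admissible;*
2. *for some $k$, the matrix $A\oplus I_k$ is induced on $H_1(M;\mathbb Z)\cong\mathbb Z^{d+k}$ by a volume-preserving minimal $C^\infty$ diffeomorphism of a closed aspherical manifold $M$.*

**Theorem 5.3.** *Let $A\in GL(d,\mathbb Z)$, let $1\le r<\infty$ be an integer and let $k\ge2d+3$. Then $A\oplus I_k$ is induced on $H_1(\mathbb T^{d+k};\mathbb Z)$ by a minimal $C^r$ diffeomorphism if and only if $A$ is admissible.*

**Remark 5.4.** We record some consequences and limitations.

- A complex number is an eigenvalue on $H_1$ of some minimal $C^\infty$ diffeomorphism of a closed manifold if and only if it is an algebraic unit with a Galois conjugate on the unit circle. For sufficiency, apply Theorem 5.2 to a companion matrix.
- For the polynomial (1), the bundle model with $m=5$ has dimension $19$. The toral model has $l=1$ and works in every dimension $n\ge12$.
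- By Manning's theorem [Man], the entropy of a continuous self-map of a closed manifold is at least the logarithm of its spectral radius on $H_1$. So there is a homotopy class that contains a minimal $C^\infty$ diffeomorphism and consists entirely of maps of positive entropy.
- The diffeomorphism in Theorem 5.3 depends on $r$. We do not decide whether a minimal $C^\infty$ diffeomorphism of a torus can have an eigenvalue off the unit circle, nor what the least dimension of a differentiable example is.

*Proof of Theorems 5.2 and 5.3.* Admissibility is necessary by Lemma 2.1. Suppose that $A$ is admissible. We proceed in two steps.

*1st step. In both models, minimal maps are dense in $\mathcal A$.*

By Proposition 5.1, every non-empty open set is good. For such a set $U$ and any $H\in\mathcal D$, the map $S_\alpha$ lies in the closure of $\mathcal A(H^{-1}U)$. So $HS_\alpha H^{-1}$ lies in the closure of $\mathcal A(U)$. Thus $\mathcal A(U)$ is open and dense in $\mathcal A$.

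Let $U$ run through a countable basis of $M$. By Baire's theorem, the minimal maps form a dense $G_\delta$ subset of $\mathcal A$. Choose a minimal $F$ so close to $S_0$ that the two maps are homotopic.

*2nd step. We compute the action on homology.*

In the toral model, $F$ is homotopic to $\mathrm{id}\times B$. So it induces $A\oplus I_k$ with $k=l+m+2$. Since $l\le d$ and $m>d$ is arbitrary, every $k\ge2d+3$ occurs. This proves Theorem 5.3.

In the bundle model, $F$ is homotopic to $\mathrm{id}\times B_1$. The manifold $Y$ is a torus bundle over $\Sigma$ with a zero section. Hence it is aspherical, and
$$\pi_1(Y)=(\mathbb Z^d\oplus\mathbb Z^d\oplus\mathbb Z^m)\rtimes\pi_1(\Sigma).$$
By (2), abelianization kills exactly the summand corresponding to $w$ in the fibre group. So $H_1(Y;\mathbb Z)=\mathbb Z^d\oplus\mathbb Z^m\oplus\mathbb Z^4$.

The map $B_1$ fixes the zero section pointwise, and so acts on this group as $A\oplus I_{m+4}$. Therefore $F$ induces $A\oplus I_{l+m+6}$ on $H_1(M;\mathbb Z)$. This proves Theorem 5.2. ∎
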